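# Positivity of the bracelet basis for the skein algebra of every surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove D. Thurston's conjecture that the bracelet basis of the Kauffman bracket skein algebra of every oriented surface has structure constants in $\mathbb N[q^{\pm1}]$. The new cases are the closed surfaces of genus at least two. For these we also prove that the basis is atomic. We extend quantum positivity to orbifolds. Finally, using a theorem of Queffelec, we determine all sequences of integer polynomials that give positive bases.

## 1. Introduction

Let $\Sigma$ be a compact connected oriented surface; punctures are treated as boundary circles. Put $R=\mathbb Z[q^{\pm1}]$ and $R_+=\mathbb N[q^{\pm1}]$, where $0\in\mathbb N$. The skein algebra $\mathrm{Sk}(\Sigma)$ is spanned over $R$ by link diagrams, subject to two relations. A crossing equals $q$ times its positive smoothing plus $q^{-1}$ times its negative smoothing. A *trivial* circle, meaning one that bounds a disc, equals $-q^2-q^{-2}$. The product $xy$ places $x$ above $y$.

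A *curve* is an isotopy class of nontrivial simple closed curves. A *multicurve* is a sum $\mu=\sum k_j\gamma_j$ of distinct disjoint curves with multiplicities. Multicurves form a basis of $\mathrm{Sk}(\Sigma)$ [P]. Define Chebyshev polynomials by $T_0=S_0=1$ and, for $k\ge1$,
$$T_k(y+y^{-1})=y^k+y^{-k},\qquad S_k(y+y^{-1})=y^k+y^{k-2}+\dots+y^{-k}.$$
The *bracelets* $\vartheta_\mu=\prod T_{k_j}(\gamma_j)$ form another basis. A basis is *positive* if its structure constants lie in $R_+$. Refining a conjecture of Fock and Goncharov [FoG], Thurston conjectured that the bracelet basis is always positive [T, Conjecture 4.20]; see also [LTY].

### Previous results

- Thurston [T] proved positivity at $q=1$. Felikson and Tumarkin [FT, Theorem 9.2] extended this to orbifolds with cone points of order two.
- Frohman and Gelca [FrG] proved the conjecture for the torus. Bousseau [B] proved it for the one-holed torus and the four-holed sphere.
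- Mandel and Qin [MQ] proved it for all surfaces with nonempty boundary, together with atomicity. They identified bracelets with cluster theta functions and used the positivity theorem of Davison and Mandel [DM].
- Queffelec [Q] proved that the *band* basis, defined using $S_k$, is positive on every surface except the closed torus. He left positivity of bracelets open.

Closed surfaces have no ideal triangulations, so the cluster argument does not apply to them. To our knowledge, the conjecture was open for every closed surface of genus at least two.

### New results

**Theorem A.** *The bracelet basis of $\mathrm{Sk}(\Sigma)$ is positive for every $\Sigma$.*

On a closed surface, a pants decomposition assigns to each $x\in\mathrm{Sk}(\Sigma)$ a family of series $\Phi_m(x)$, its quantum Fenchel–Nielsen expansion (§4). The next theorem is the closed-surface form of the atomicity conjectures of [FoG, MSW].

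**Theorem B.** *Let $\Sigma$ be closed of genus at least two. An element $x$ is an $R_+$-combination of bracelets if and only if, for every pants decomposition, all the series $\Phi_m(x)$ have coefficients in $R_+$.*

**Theorem C.** *Suppose that $\chi(\Sigma)<0$, that $\Sigma$ has boundary curves $p_1,\dots,p_r$, and that $\Sigma$ is not the four-holed sphere. The bracelets without peripheral components form a basis over $R[p_1,\dots,p_r]$ with structure constants in $R_+[p_1,\dots,p_r]$.*

Setting $p_j=2\cos(\pi/n_j)\ge0$ gives quantum positivity, with nonnegative real coefficients, for orbifolds with cone points of any orders $n_j\ge2$. This does not follow from Theorem A, because $T_k(p_j)$ can become negative. Corollary 6.1 allows arcs and quantizes [FT, Theorem 9.2]. The exception in Theorem C is necessary: on the four-holed sphere, $p_1p_2p_3p_4+\sum p_j^2+(q^2-q^{-2})^2$ is a structure constant (see [LTY, B]).

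Let $P=(P_k)_{k\ge0}$ be a sequence of monic integer polynomials with $\deg P_k=k$. Call $P$ *admissible* if:

1. every $P_k$ is an $\mathbb N$-combination of the $T_j$;
2. every $S_k$ is an $\mathbb N$-combination of the $P_j$;
3. every $P_kP_l$ is an $\mathbb N$-combination of the $P_j$.

**Theorem D.** *Suppose that $\chi(\Sigma)<0$ and that $\Sigma$ is not a pair of pants. The basis $\{\prod P_{k_j}(\gamma_j)\}$ is positive if and only if $P$ is admissible.*

Both $T$ and $S$ are admissible. So is the sequence of irreducible characters of $SL_2$ in any prime characteristic, since $S_k$ is a Weyl character. Thus there are infinitely many positive bases.

### Method and credit

We induct on intersection numbers. In §2 we reduce to the product of two curves $\alpha,\beta$ meeting $n$ times. In §3 we show that any term of $\alpha\beta$ that might have a negative coefficient lies in a pants decomposition whose curves meet $\alpha$ and $\beta$ fewer than $n$ times. By induction, $\alpha$ and $\beta$ have positive expansions in this decomposition. The coefficient can then be read from the product of the two expansions (§§4–5).

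Lemma 2.2 adapts an observation about Chebyshev polynomials of quantum traces, due to Allegretti and Kim (see [CKKO, §1]). The expansions $\Phi_m$ come from [MP, DS]. Extracting a coefficient in a limiting chart is modelled on [GHKK, MQ].

Apart from [FrG] for the torus, the proofs of Theorems A–C use no earlier positivity theorem. They use Temperley–Lieb recoupling [KL, MV], Dehn–Thurston coordinates, and the following two inequalities. Here $i$ is geometric intersection number, $t_\gamma$ is a Dehn twist, $\delta$ is a curve, and $\gamma_1,\dots,\gamma_l$ are distinct disjoint curves:
$$i(t_\gamma^j\mu,\delta)\ge |j|\,i(\mu,\gamma)\,i(\gamma,\delta)-i(\mu,\delta),\tag{1.1}$$
$$i(t_{\gamma_1}^{n_1}\cdots t_{\gamma_l}^{n_l}\delta,\delta)\ge\sum_j(|n_j|-2)\,i(\delta,\gamma_j)^2.\tag{1.2}$$
See [FM, Proposition 3.4] and [I, Lemma 4.2].

## 2. Reduction to two curves

In this section only, $P$ is any admissible sequence and $\vartheta_\mu=\prod P_{k_j}(\gamma_j)$. Conditions 1 and 2 force $P_1(\gamma)=\gamma$. Write $\langle x,\mu\rangle$ for the coefficient of $\vartheta_\mu$ in $x$. Call $x$ *positive* if all these coefficients lie in $R_+$.

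For a curve $\gamma$, let $F_k^\gamma$ be the span of the diagrams meeting $\gamma$ at most $k$ times. It has basis $\{\vartheta_\mu: i(\gamma,\mu)\le k\}$, and $F^\gamma_kF^\gamma_l\subset F^\gamma_{k+l}$.

Suppose $k=i(\gamma,\mu)>0$, and put $\mu$ in minimal position with $\gamma$. Cut along $\gamma$ and reglue so that each strand joins the next one. We call this a *shift* and denote the result by $X_\gamma\mu$; it is Luo's product [L].

A shift does not change the arcs in the cut surface, so it creates no bigon. Hence $X_\gamma$ permutes the multicurves that meet $\gamma$ exactly $k$ times. It fixes the components disjoint from $\gamma$, and every other component of $X_\gamma\mu$ crosses $\gamma$ essentially. On these multicurves $X_\gamma^k=t_\gamma^{\pm1}$. The same remarks apply to simultaneous shifts along disjoint curves, and such shifts commute.

A *state* of a diagram is the result of smoothing all its crossings. It is *constant* if all the smoothings have the same sign.

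**Lemma 2.1.** *Let $k=i(\gamma,\mu)>0$ and $X=X_\gamma$. The constant states of $\gamma\cup\mu$ are $X^{\pm1}\mu$. Every other state can be isotoped to meet $\gamma$ at most $k-2$ times. With a suitable convention for the direction of $X$, modulo $F^\gamma_{k-1}$,*
$$\gamma\vartheta_\mu\equiv q^k\vartheta_{X\mu}+q^{-k}\vartheta_{X^{-1}\mu},\qquad \vartheta_\mu\gamma\equiv q^{-k}\vartheta_{X\mu}+q^{k}\vartheta_{X^{-1}\mu}.$$

*Proof.* Work in an annulus around $\gamma$. A constant state joins each strand to the next. A nonconstant state has sign changes of both types along $\gamma$, which give a turnback on each side of the annulus.

This proves the formulas for multicurves. Applying $P$ to the components that cross $\gamma$ changes nothing modulo $F^\gamma_{k-1}$. The remaining components are common to all terms. ∎

Consider the statement
$$(\mathrm{Pos}_n)\qquad \vartheta_\mu\gamma\ \text{ is positive whenever $\gamma$ is a curve and } i(\gamma,\mu)\le n.$$
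Reversing all crossings is an anti-automorphism that inverts $q$ and fixes each $\vartheta_\mu$. So the order of the two factors is immaterial. Condition 3 gives $(\mathrm{Pos}_0)$.

**Lemma 2.2.** *Assume $(\mathrm{Pos}_n)$. If $x$ is positive and lies in $F_n^\gamma$ for every component $\gamma$ of $\nu$, then $x\vartheta_\nu$ is positive.*

*Proof.* Multiplication by one component of $\nu$ preserves $F_n^\gamma$ for every component $\gamma$. So we may take $\nu=k\gamma$ and $x=\vartheta_\mu$. If $i(\gamma,\mu)=0$, use condition 3. Otherwise, by condition 1, it suffices to show that every $\vartheta_\mu T_k(\gamma)$ is positive.

Write $F_n^\gamma=F_0^\gamma\oplus V$, where $V$ is spanned by the basis elements that cross $\gamma$. Call an operator positive if its matrix entries lie in $R_+$. Let $Y$ be right multiplication by $\gamma$, and define $U$ on $V$ by
$$U\vartheta_\mu=q^{-i(\gamma,\mu)}\vartheta_{X_\gamma\mu}.$$
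Both $U$ and $U^{-1}$ are positive. Let $Y_0$ equal $Y$ on $F_0^\gamma$ and $U+U^{-1}$ on $V$. By Lemma 2.1, $G=Y-Y_0$ is the part of $Y$ that strictly lowers the intersection number with $\gamma$. It is positive by $(\mathrm{Pos}_n)$.

Put $D=1-zY_0+z^2$. As formal power series in $z$,
$$\sum_kT_k(Y)z^k=(1-z^2)(D-zG)^{-1}=\sum_{j\ge0}(zD^{-1}G)^j\,(1-z^2)D^{-1}.$$
On $V$, the rightmost factor is
$$(1-z^2)D^{-1}=1+\sum_{k\ge1}(U^k+U^{-k})z^k,$$
which is positive. The operator $D^{-1}=\sum S_k(Y_0)z^k$ is positive on $V$, and it is positive on $F_0^\gamma$ by conditions 2 and 3. Hence $T_k(Y)$ sends basis elements of $V$ to positive elements. ∎

**Proposition 2.3.** *Let $n\ge1$. Assume $(\mathrm{Pos}_{n-1})$, and assume that $\alpha\beta$ is positive for all curves with $i(\alpha,\beta)=n$. Then $(\mathrm{Pos}_n)$ holds. If $(\mathrm{Pos}_n)$ holds for all $n$, the basis is positive.*

*Proof.* Let $i(\gamma,\mu)=n$. If every component of $\mu$ meets $\gamma$ fewer than $n$ times, Lemma 2.2 with $x=\gamma$ shows that $\gamma\vartheta_\mu$ is positive.

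Otherwise $\mu=\beta+\nu$, where $i(\gamma,\beta)=n$ and $\nu$ is disjoint from $\gamma$ and $\beta$. Then apply Lemma 2.2 with $x=\gamma\beta$. The last assertion also follows from Lemma 2.2. ∎

**Proof of Theorem D.** Conditions 1 and 2 are necessary by [LTY, Theorem 1]. Condition 3 is necessary because $P_k(\gamma)P_l(\gamma)$ must be positive.

Conversely, by Queffelec's theorem, a product of two curves is an $R_+$-combination of bands. By condition 2, it is positive in the basis defined by $P$. Apply Proposition 2.3. ∎

From now on $P=T$. Theorem D already gives Theorem A in all the new cases. We now give a proof that does not use [Q] and that also yields Theorems B and C.

## 3. Short pants decompositions

Let $\alpha,\beta$ be curves in minimal position, with $n=i(\alpha,\beta)$. Monomials are $\mathbb N$-combinations of the $T_k$. So a state without trivial circles contributes a positive element to $\alpha\beta$. Constant states have no trivial circles.

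**Lemma 3.1.** *If $n\le2$, then $\alpha\beta$ is positive.*

*Proof.* For $n\le1$ all states are constant. Let $n=2$.

If the two intersection points have opposite signs, each circle of a nonconstant state consists of one arc of $\alpha$ and one arc of $\beta$. It is nontrivial by minimal position.

If the signs agree, a neighbourhood of $\alpha\cup\beta$ is a torus with two boundary circles $d_1,d_2$, and
$$\alpha\beta=q^2a_1a_2+q^{-2}b_1b_2+d_1+d_2 .$$
Each $d_j$ bounds a pair of pants with $a_1,a_2$, and another with $b_1,b_2$. If some $d_j$ is trivial, then $a_1=a_2$ and $b_1=b_2$. The first two terms then equal $q^2T_2(a_1)+q^{-2}T_2(b_1)+2(q^2+q^{-2})$, which absorbs the at most two trivial circles. ∎

**Lemma 3.2.** *Suppose $\chi(\Sigma)<0$ and $n\ge3$. Let $\sigma$ be a state of $\alpha\cup\beta$ containing a trivial circle. There is a pants decomposition $\mathcal C$ containing every nonperipheral curve of $\sigma$ such that $i(c,\alpha)<n$ and $i(c,\beta)<n$ for all $c\in\mathcal C$.*

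*Proof.* At each crossing draw a *chord*, a short arc joining the two smoothed strands. Surgery along the chord changes the smoothing. The union $\Xi$ of $\sigma$ and the $n$ chords is a connected graph. Each of $\alpha,\beta$ is isotopic to a cycle in $\Xi$.

Call a system of disjoint circles *short* if each circle has intersection number less than $n$ with both $\alpha$ and $\beta$. We have two criteria.

- **(a)** A nonconstant state is short, by Lemma 2.1. In particular, $\sigma$ is short.
- **(b)** A system that misses $\sigma$ and crosses the chords fewer than $n$ times in total is short.

Label the two sides of each circle of $\sigma$ *upper* and *lower*. Call a chord upper, lower or *mixed*, according to the sides on which its ends lie.

We can choose the labels so that the number $k$ of mixed chords is less than $n$. If $\sigma$ has several circles, some chord joins two different circles, and we make that chord upper. If $\sigma$ is a single circle, it is trivial and hence separating, so no chord is mixed.

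We now grow a subsurface $W$, starting from an annular neighbourhood of $\sigma$, by attaching 1-handles one at a time. We record $\partial W$ at every stage, enlarging $W$ slightly so that all recorded circles are disjoint. The region added at each stage consists of annuli and one pair of pants.

*Step 1.* Attach handles along the set $E$ of upper chords. At each stage, the upper boundary of $W$ is the state obtained from $\sigma$ by changing the smoothing at the chords used so far. Once all of $E$ has been used, the upper boundary crosses only the mixed chords, once each. It is then short by (b).

We order $E$ so that the intermediate states are short by (a). Let $M_+$ and $M_-$ be the sets of crossings smoothed positively and negatively in $\sigma$. Both are nonempty. We need that no proper initial segment of $E$ equals $M_+$ or $M_-$.

If $E$ is contained in one of these sets, any order works. Otherwise, since $n\ge3$, one of them has at least two elements, say $M_+$. Start with an element of $E\cap M_+$, followed by an element of $E\cap M_-$.

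Treat the lower chords and the lower boundary in the same way.

*Step 2.* The mixed chords now join the upper boundary of $W$ to the lower boundary. Their endpoints cut the lower boundary into $k$ arcs, together with some uncut circles. For each such arc, take the path that runs down the chord at one end, along the arc, and up the chord at the other end. Push this path slightly into the adjacent complementary region.

We obtain $k$ disjoint arcs that miss $\Xi$ and have their ends on the upper boundary. Attach handles along them, one at a time. At every stage the upper boundary crosses the chords exactly $k$ times, so it is short by (b).

*Step 3.* The complement of $W$ now consists of annuli adjacent to the lower boundary and of regions disjoint from $\Xi$. Cut the latter into discs, annuli and pairs of pants. The new circles are short by (b).

The recorded circles are short, include a copy of $\sigma$, and cut $\Sigma$ into spheres with at most three holes. Deleting all the trivial circles only caps some of these holes, and it leaves annuli and pairs of pants. The distinct nonperipheral curves that remain form $\mathcal C$. ∎

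## 4. Expansion along a pants decomposition

Let $\Sigma$ be closed of genus at least two. Fix a pants decomposition $\mathcal C$ with dual graph $\Gamma$. Thicken $\Gamma$ to an oriented surface $\widetilde\Gamma$. Identify $\Sigma$ with the boundary of the handlebody $H=\widetilde\Gamma\times[0,1]$, so that the curves of $\mathcal C$ are the meridians of the edges.

The algebra $\mathrm{Sk}(\Sigma)$ acts on the skein module of $H$ over $\mathbb C(q)$. This module has a basis $v_a$, obtained by colouring the edges of $\Gamma$ with Jones–Wenzl idempotents. The colourings $a\in\mathbb N^{\mathcal C}$ are those that have even sum and satisfy the triangle inequalities at each vertex. Below, $m\in\mathbb Z^{\mathcal C}$ always has even sum at each vertex.

Put
$$\zeta=\sqrt{-1},\quad s_c=-\zeta q^{a_c+1},\quad Q_c=s_c^2=-q^{2a_c+2},$$
$$\operatorname{ch}y=y+y^{-1},\quad \{j\}=q^{2j}-q^{-2j}.$$
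We use the following standard facts [KL, MV, DS].

- **(H1)** $c\,v_a=(\operatorname{ch}Q_c)\,v_a$ for $c\in\mathcal C$.
- **(H2)** $\mu\, v_a$ is a combination of the $v_{a+m}$ with $|m_c|\le i(\mu,c)$ for all $c$.
- **(H3)** The twist $t_c$ extends over $H$ and multiplies $v_a$ by $((-1)^{a_c}q^{a_c(a_c+2)})^{\pm1}$.

Regard the $s_c$ also as variables, and let
$$\mathcal R=\mathbb C(q)\big[s_c^{\pm1},\ (1-q^jQ_c^{-2})^{-1}: c\in\mathcal C,\ j\in\mathbb Z\big].$$
Call $a$ *deep* if all its triangle inequalities hold with a sufficiently large margin. Elements of $\mathcal R$ can be evaluated at deep colourings and are determined by these values.

Give each $Q_c$ degree one. Expanding the denominators embeds $\mathcal R$ in the ring of series $\sum_{d\le d_0}f_d$, where $f_d$ is a homogeneous Laurent polynomial of degree $d$ in the $s_c$. A series is *positive* if all its coefficients lie in $R_+$. A sequence tends to zero if its degree tends to $-\infty$. Write $f\doteq g$ if $f/g$ is a monomial $q^js^v$.

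### 4.1 Extremal coefficients

Call $\mu$ *$m$-extremal* if $i(\mu,c)=|m_c|$ for all $c\in\mathcal C$.

**Lemma 4.1.** *If $\mu$ is $m$-extremal, the coefficient of $v_{a+m}$ in $\vartheta_\mu v_a$ is given, for deep $a$, by a positive element of $\mathcal R$.*

*Proof.* A component $c\in\mathcal C$ of multiplicity $w\ge1$ contributes $\operatorname{ch}(Q_c^w)$. For the other components, the lower terms of the Chebyshev polynomials contribute nothing, by (H2). So we may assume that $\mu$ has no component in $\mathcal C$, and compute with $\mu$ itself.

*Fusion.* Cut $H$ into balls along the meridian discs. At each disc, fuse the strands of $\mu$ with the edge, one at a time. Fusing a strand with colour $a$ gives colour $a+1$ with coefficient $1$, and colour $a-1$ with coefficient $-\{a\}/\{a+1\}$. To reach $v_{a+m}$, all $k=|m_c|$ strands at $c$ must be fused with the sign $\varepsilon$ of $m_c$. Three rules then apply.

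**(F1)** A turnback of two strands next to the fusion gives zero, since $k-2$ strands cannot change the colour by $k$. Hence a crossing of two strands there gives $q^{\pm1}$.

**(F2)** A strand passing over the edge contributes the half-twist coefficient. This is $(q^{a})^{\pm1}$ for $\varepsilon=1$ and $(-q^{-a-2})^{\pm1}$ for $\varepsilon=-1$. In both cases it equals $(\zeta q^{-1}s^{\varepsilon})^{\pm1}$. So there is a fixed $\omega=\pm\zeta$ such that passing from left to right contributes $\doteq\omega$, and passing from right to left contributes $\doteq\omega^{-1}$. Left and right refer to the direction of travel; reversing that direction does not change the type of the passage.

**(F3)** Shifting the $k$ ends of a diagram in a ball by one step around $c$ multiplies its value by $(q^kQ_c^{\varepsilon})^{\pm1}$. Indeed, let $f,f_+,f_-$ be the values of the diagram and its two shifts. Place a copy of $c$ above the diagram, or below it. By (F1) only the constant states survive, so (H1) gives
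$$q^kf_++q^{-k}f_-=\operatorname{ch}(q^{2\varepsilon k}Q_c)\,f,\qquad q^{-k}f_++q^kf_-=\operatorname{ch}(Q_c)\,f.$$
The solution is $f_\pm=(q^kQ_c^\varepsilon)^{\pm1}f$.

*Standard position.* By Dehn–Thurston coordinates, the numbers $|m_c|$ determine $\mu$ up to shifts. By (F3), we may assume that $\mu$ crosses each meridian on the top face of $H$. We may also assume that all arcs joining different boundary circles of a pair of pants lie on that face.

Place each end of each arc to the left of its edge, as seen from the vertex. Then each strand passes over $\Gamma$ once from left to right at its disc. Each arc joining different boundary circles passes over $\Gamma$ once from right to left.

Within a ball, put the arcs at different heights. By (F1), we can absorb them into the vertex one at a time, starting with the lowest, at the cost of a power of $q$. Disjoint arcs can be absorbed in any order.

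*Arcs joining different boundary circles.* Let the current colours at the vertex be $a_1,a_2,a_3$. Put
$$e_0=\tfrac12(a_1+a_2+a_3)+1,\qquad e_1=\tfrac12(a_2+a_3-a_1),$$
$$u_0=q^{-1}s_1s_2s_3,\qquad u_1=q^{-1}s_2s_3/s_1.$$
Define $e_2,e_3,u_2,u_3$ symmetrically, and let $b_j=\operatorname{ch}u_j$. Then $-\{e_0\}=\zeta b_0$, and $\{e_j\}=\zeta b_j$ for $j=1,2,3$.

By the triangle rules of recoupling theory [MV, MP], an arc along the corner between edges 1 and 2 contributes
$$1,\qquad \frac{\{e_1\}}{\{a_2\}},\qquad \frac{\{e_2\}}{\{a_1\}},\qquad -\frac{\{e_0\}\{e_3\}}{\{a_1\}\{a_2\}}$$
for the signs $(+,+)$, $(+,-)$, $(-,+)$, $(-,-)$ respectively. Thus an arc with $h$ negative ends contributes
$$\doteq\ \omega^{-1}\zeta^h\,\frac{\text{numerator}}{\prod\{a\}}.\tag{4.1}$$
The product is over the negative ends, and $a$ is the colour just before that end is fused. The numerators are given in the first row of this table.

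| ends on edges | $(+,+)$ | $(+,-)$ | $(-,+)$ | $(-,-)$ |
|---|---|---|---|---|
| $1,2$ | $1$ | $b_1$ | $b_2$ | $b_0b_3$ |
| $1,1$ | $b_1$ | – | – | $b_0b_2b_3$ |

*Arcs returning to the same boundary circle.* We show that (4.1) also holds for these arcs, with the second row of the table. Take such an arc with both ends on edge 1, of sign $\varepsilon$. Place above it an arc from 2 to 3 with signs $(+,+)$; this extra arc contributes $\doteq\omega^{-1}$.

The two arcs cross once. Each smoothing consists of an arc from 1 to 2 and an arc from 1 to 3. By the first row and (F3), each smoothing contributes $\doteq\omega^{-2}$ if $\varepsilon=1$, and $\doteq\omega^{-2}\zeta^2b_2b_3/(\{a_1\}\{a_1-1\})$ if $\varepsilon=-1$.

The two smoothings differ by one shift at each of the three boundary circles. By (F3), the ratio of the two terms is $q^jQ_1^{\varepsilon w_1}Q_2^{w_2}Q_3^{w_3}$, where $j$ and the signs $w_l=\pm1$ do not depend on $\varepsilon$.

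For $\varepsilon=1$ the calculation is valid for all colourings. The sum must vanish when $a_1=a_2+a_3$, because $(a_1+2,a_2,a_3)$ then violates a triangle inequality. This forces the ratio to be $(q^{-2}Q_1^{-\varepsilon}Q_2Q_3)^{\pm1}$. That is $u_1^{\pm2}$ for $\varepsilon=1$ and $u_0^{\pm2}$ for $\varepsilon=-1$. The second row follows.

*The product.* There are as many arcs as strands through the discs, so the powers of $\omega$ cancel. A negative fusion from colour $a$, combined with the factor $\zeta/\{a\}$ from each side of the disc, gives $1/(\{a\}\{a+1\})$. The coefficient is therefore
$$\doteq\ \prod_{\text{arcs}}(\text{numerator})\ \Big/\prod_{c:\,m_c<0}\ \prod_{j=0}^{|m_c|-1}\{a_c-j\}\{a_c-j+1\}.\tag{4.2}$$
Changing the current colours multiplies the $s_c$ by powers of $q$, so all the numerators are positive. Also
$$\{a_c-j\}\doteq-(1-q^{4j+4}Q_c^{-2}),$$
and these factors occur in pairs. Hence (4.2) is positive. ∎

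### 4.2 The full expansion

The next lemma is essentially contained in [DS]. We include a short proof.

**Lemma 4.2.** *For each $x\in\mathrm{Sk}(\Sigma)$ there are unique $\Phi_m(x)\in\mathcal R$, almost all zero, such that $x\,v_a=\sum_m\Phi_m(x)\,v_{a+m}$ for deep $a$.*

*Proof.* Take $x=\vartheta_\mu$ and induct on $\sum_c i(\mu,c)$. By (H2) and Lemma 4.1, we may assume that $k=i(\mu,c)>|m_c|$ for some $c$. By Lemma 2.1,
$$x'=c^2x+xc^2-\operatorname{ch}(q^{2k})\,cxc+\{k\}^2x$$
lies in $F^c_{k-1}$. No intersection number with another curve of $\mathcal C$ has increased, so the induction hypothesis applies to $x'$.

By (H1), the coefficient of $v_{a+m}$ in $x'v_a$ is its coefficient in $xv_a$ multiplied by
$$\big(\operatorname{ch}(q^{2m_c})-\operatorname{ch}(q^{2k})\big)\,q^{2m_c}Q_c^2\,(1-q^{2k-2m_c}Q_c^{-2})(1-q^{-2k-2m_c}Q_c^{-2}).$$
This is a unit of $\mathcal R$. ∎

Let $f^{[m]}$ be the result of substituting $q^{m_c}s_c$ for each $s_c$ in $f$. This substitution preserves positivity, and
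$$\Phi_0(xy)=\sum_m\Phi_{-m}(x)^{[m]}\,\Phi_m(y).\tag{4.3}$$

Identify $\mathbb N^{\mathcal C}$ with the multicurves supported on $\mathcal C$. Put $\Lambda=N\sum_{c\in\mathcal C}c$.

**Lemma 4.3.** *For all $x$ and $m$,*
$$\Phi_m(x)=\lim_{N\to\infty}\ Q^{-\Lambda}\sum_{\nu\ m\text{-extremal}}\langle x\vartheta_\Lambda,\nu\rangle\,\Phi_m(\vartheta_\nu).$$
*In particular, if $x\vartheta_\Lambda$ is positive for all $N$, then every $\Phi_m(x)$ is positive.*

*Proof.* By (H1),
$$Q^{-\Lambda}\Phi_m(x\vartheta_\Lambda)=\Phi_m(x)\prod_c(1+Q_c^{-2N}),$$
which tends to $\Phi_m(x)$. We must show that the non-extremal terms of $x\vartheta_\Lambda$ disappear in the limit. All constants $O(1)$ below are independent of $N$ and $\nu$.

Choose $k\ge1$ with $x\in F_k^c$ for all $c$. Any $\nu$ occurring in $x\vartheta_\Lambda$ has $k_c:=i(\nu,c)\le k$. By Dehn–Thurston coordinates,
$$\nu=\sum_cw_c\,c+\Big(\prod_ct_c^{j_c}\Big)\nu_0,$$
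where $\nu_0$ belongs to a fixed finite set of multicurves with no components in $\mathcal C$. Here $w_c=0$ if $k_c>0$, and we take $j_c=0$ if $k_c=0$.

Choose a curve $\delta_c$ that crosses $c$ and no other curve of $\mathcal C$. The filtration $F^{\delta_c}$ gives $i(\nu,\delta_c)\le N\,i(c,\delta_c)+O(1)$. By (1.1),
$$w_c+|j_c|k_c\le N+O(1).$$

By (H3), applying $t_c$ multiplies $\Phi_m$ by $(q^{m_c^2}Q_c^{m_c})^{\pm1}$. Hence
$$\deg\Phi_m(\vartheta_\nu)\le\sum_c\big(w_c+|j_c||m_c|\big)+O(1).$$
Suppose that $\Phi_m(\vartheta_\nu)\ne0$ and $\nu$ is not $m$-extremal. Then $|m_c|\le k_c$ for all $c$, with at least one strict inequality. So the degree is at most $N|\mathcal C|-N/k+O(1)$. After multiplication by $Q^{-\Lambda}$, it tends uniformly to $-\infty$.

The last assertion follows from Lemma 4.1. ∎

**Lemma 4.4.** *For $\lambda\in\mathbb N^{\mathcal C}$, the coefficient of $Q^\lambda$ in $\Phi_0(x)$ is $\langle x,\lambda\rangle$.*

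*Proof.* Take $x=\vartheta_\mu$. If $\mu$ is supported on $\mathcal C$, the claim follows from (H1).

Otherwise, let $\gamma_1,\dots,\gamma_l$ be the components of $\mu$ not in $\mathcal C$, with multiplicities $k_j$. Each crosses $\mathcal C$, so $d_j=i(\gamma_j,\Lambda)>0$. By Lemma 4.3, the coefficient in question equals $\langle\vartheta_\mu\vartheta_\Lambda,\Lambda+\lambda\rangle$ for large $N$. We show that this is zero.

Let $\Lambda_1\ne0$ be the part of $\Lambda$ supported on the curves that cross some $\gamma_j$. Multiplying $\vartheta_\Lambda$ by the factors of $\vartheta_\mu$ supported on $\mathcal C$ gives a sum of terms $\vartheta_{\Lambda_1+\kappa}$, with $\kappa\in\mathbb N^{\mathcal C}$ disjoint from all the $\gamma_j$.

Work in $\bigcap_jF^{\gamma_j}_{d_j}$, modulo the bracelets that meet some $\gamma_j$ fewer than $d_j$ times. The bracelet $\vartheta_{\Lambda+\lambda}$ is not among those discarded. By Lemma 2.1, left multiplication by $T_{k_j}(\gamma_j)$ acts on this quotient as
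$$q^{k_jd_j}X_{\gamma_j}^{k_j}+q^{-k_jd_j}X_{\gamma_j}^{-k_j}.$$
So a nonzero coefficient would give
$$\Lambda+\lambda=X\Lambda_1+\kappa,\qquad X=\prod_jX_{\gamma_j}^{\pm k_j}.$$

Comparing intersection numbers shows that $\lambda$ is disjoint from all the $\gamma_j$. Comparing the components that cross some $\gamma_j$ then gives $X\Lambda_1=\Lambda_1$.

A suitable power of $X$ acts on $\Lambda_1$ as a multitwist $t=\prod t_{\gamma_j}^{n_j}$ with all $|n_j|\ge3$. Since $t$ preserves $\Lambda_1$, any component $\delta$ of $\Lambda_1$ satisfies $i(t\delta,\delta)=0$. This contradicts (1.2). ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** The sphere is trivial, and the torus is treated in [FrG]. If $\Sigma$ has boundary, cap each boundary circle with a one-holed torus. Distinct multicurves remain distinct, so positivity for the closed surface implies positivity for $\Sigma$. We may therefore assume that $\Sigma$ is closed of genus at least two.

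By Proposition 2.3 and Lemma 3.1, it suffices to prove that $\alpha\beta$ is positive when $i(\alpha,\beta)=n\ge3$, assuming $(\mathrm{Pos}_{n-1})$.

Fix a multicurve $\lambda$. If no state with a trivial circle contributes to $\langle\alpha\beta,\lambda\rangle$, this coefficient lies in $R_+$. Otherwise $\lambda$ is contained in such a state. Lemma 3.2 then gives a pants decomposition $\mathcal C$ that supports $\lambda$ and satisfies $\alpha,\beta\in F^c_{n-1}$ for all $c\in\mathcal C$.

By Lemma 2.2, $\alpha\vartheta_\Lambda$ and $\beta\vartheta_\Lambda$ are positive for all $N$. By Lemma 4.3, all $\Phi_m(\alpha)$ and $\Phi_m(\beta)$ are positive. By (4.3), so is $\Phi_0(\alpha\beta)$. Lemma 4.4 now gives $\langle\alpha\beta,\lambda\rangle\in R_+$. ∎

**Proof of Theorem B.** If $x$ is positive, then so is $x\vartheta_\Lambda$ by Theorem A, and Lemma 4.3 applies. The converse follows from Lemma 4.4, because every multicurve is supported on some pants decomposition. ∎

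## 6. Orbifolds

**Proof of Theorem C.** Put $R'=R[p_1,\dots,p_r]$ and $R'_+=R_+[p_1,\dots,p_r]$. Treat peripheral curves as scalars, and let "curve" mean nonperipheral curve. Lemmas 2.1, 2.2, 3.1 and 3.2 and Proposition 2.3 hold over $R'_+$ with the same proofs.

*Reduction to one product.* Cap the boundary circles with one-holed tori. Extend a pants decomposition $\mathcal C$ of $\Sigma$ to the closed surface, so that it includes the boundary curves $p$. For $x\in\mathrm{Sk}(\Sigma)$, only vectors $m$ supported on $\mathcal C$ occur, and the denominators of $\Phi_m(x)$ involve only the $Q_c$ with $c\in\mathcal C$.

Regard the $s_p$ as scalars of degree zero, with $p=\operatorname{ch}Q_p$. Lemmas 4.3 and 4.4 then hold over $R'$, with the same proofs and with $\Lambda$ supported on $\mathcal C$.

For each $m$, fix an $m$-extremal multicurve $\mu_m=\mu_{-m}$ with no components in $\mathcal C$. Put $\rho_m=\Phi_m(\mu_m)$; it is nonzero by (4.2). For any $m$-extremal $\nu$, (F3) gives $\Phi_m(\vartheta_\nu)/\rho_m\in R_+[Q_c^{\pm1}:c\in\mathcal C]$. By Lemma 4.3,
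$$\Phi_m(x)=f_m(x)\,\rho_m,$$
where $f_m(x)$ is a series with coefficients in $R'$. These coefficients lie in $R'_+$ if every $x\vartheta_\Lambda$ is positive over $R'_+$.

By (4.3), the proof in §5 goes through once we know that
$$W_m=\rho_{-m}^{[m]}\,\rho_m$$
has coefficients in $R'_+$.

*Computing $W_m$.* Compute its two factors by (4.2), absorbing the arcs in opposite orders. Each arc then passes once in each direction between the same two triples of colours.

Consider an arc with an end on edge 1. Evaluate at the triple in which $a_1$ is larger, and put $y=q^{-2}Q_1$. By the table, an arc from 1 to 2 has total numerator
$$b_0b_3=\operatorname{ch}Q_3+\operatorname{ch}(yQ_2)\qquad\text{or}\qquad b_2\operatorname{ch}(q^2u_1)=\operatorname{ch}Q_3+\operatorname{ch}(y/Q_2).$$
An arc from 1 to 1 has the product of these two expressions.

If the pair of pants has at most one peripheral boundary circle, we may label that circle 3. The numerators then have coefficients in $R'_+$.

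If circles 2 and 3 are peripheral curves $p$ and $p'$, the numerator of an arc from 1 to 1 is
$$\{a_1\}^2+p^2+p'^2+pp'\operatorname{ch}y .$$
The two steps between colours $a_1$ and $a_1-2$ supply the denominator $\{a_1+1\}\{a_1\}^2\{a_1-1\}$. The quotient has coefficients in $R'_+$. No denominator is needed twice, since two such pairs of pants can share a curve only when $\Sigma$ is the four-holed sphere.

Hence $W_m\doteq g$ for a nonzero series $g$ with coefficients in $R'_+$.

*Removing the monomial.* It remains to show that $W_m/g$ involves no $s_p$. It suffices to show that $W_m$ is invariant under each substitution $s_p\mapsto s_p^{-1}$.

Since $\rho_0=1$, every $\Phi_0(x)$ is invariant. For a polynomial $h$ in the curves of $\mathcal C$,
$$\Phi_0(\mu_mh\mu_m)=\sum_l h\big((\operatorname{ch}(q^{2l_c}Q_c))_{c\in\mathcal C}\big)\,\Phi_{-l}(\mu_m)^{[l]}\,\Phi_l(\mu_m).$$
The finitely many points at which $h$ is evaluated are distinct and involve no $s_p$. By interpolation, each product $\Phi_{-l}(\mu_m)^{[l]}\Phi_l(\mu_m)$ is invariant. The product with $l=m$ is $W_m$. ∎

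Muller's skein algebra [M] also allows arcs ending at a nonempty finite set of marked points on $\partial\Sigma$. Its bracelets are systems of disjoint arcs, normalized by a power of $q^{1/2}$, multiplied by bracelets of loops disjoint from the arcs.

**Corollary 6.1.** *Treat the unmarked boundary circles $p_j$ of a marked surface as scalars. The bracelet basis of Muller's algebra then has structure constants in $\mathbb N[q^{\pm1/2}][p_1,\dots,p_r]$.*

*Proof.* Superpose two bracelets, and spread the arc ends at each marked point along the boundary in order of height. Attach a band to the surface joining the two ends of each arc. Cap every boundary circle other than the $p_j$ with a one-holed torus. The new surface has positive genus, so Theorem C applies to it.

Closing up arcs through the bands commutes with smoothing crossings. It is injective on crossingless diagrams with the given endpoints, since each band is crossed exactly once. It takes bracelets to bracelets, since a curve through a band has multiplicity one. So the product is a positive combination of bracelets with the given endpoints.

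Moving the ends back to the marked points turns each of these into zero or a power of $q^{1/2}$ times a bracelet. ∎

Setting all $p_j=0$ gives the quantum version of [FT, Theorem 9.2], with boundary coefficients. As in [FT, §5], a pending arc is represented by an arc around its cone point, and a semi-closed loop by a loop around its two cone points.
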